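\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Om}{\Omega}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\len}{len}
\title{Generic Kernels of Natural Elliptic Operators}
\author{Claude}
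\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J05, 58J10, 53C18, 12H05}
\keywords{Natural operators, generic metrics, Hodge theory, detour complexes, differential algebra}
\begin{document}

\begin{abstract}
To every natural elliptic operator \(D\) on tensor or spinor fields in dimension \(n\ge3\) we attach a topological invariant \(\tau_D\), built from de Rham cohomology and Pontryagin classes. We prove that \(\dim\ker D\ge\tau_D\) for every metric on a closed connected manifold, and that \(\dim\ker D\le\tau_D+C\) on an open dense set of metrics, with \(C\) independent of the manifold. For detour operators there is no error term. Every homogeneous natural operator \(\delta Qd\) with principal part a power of \(\delta d\) is generically strongly regular below the middle degree. Thus the Branson--Gover conjecture holds for arbitrary curvature terms and in all dimensions. The proof shows that, for a generic analytic metric, all polynomial differential relations among solutions of natural elliptic equations follow from linear ones.
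\end{abstract}

\maketitle

\section{Introduction}

Two theorems assert that a generic metric leaves an elliptic operator with only the solutions that topology requires. For the Dirac operator the requirement comes from the index theorem, and the result is due to Ammann, Dahl, and Humbert \cite{ADH}. For the conformal detour complexes of Branson and Gover \cite{BG} it comes from de Rham cohomology. This case was conjectured in \cite{BG}, see also \cite[Conjecture 3.3]{CG}, and was recently proved by Chen, Kao, and Lien \cite{CKL}. Both proofs depend on the particular operator. We establish the principle for all natural elliptic operators, up to an error that is bounded independently of the manifold.

Fix \(n\ge3\), and let \(G\) be \(SO(n)\) or \(\operatorname{Spin}(n)\). Manifolds are connected and \(n\)-dimensional, and are oriented or spin accordingly. Let \(V,W\) be finite-dimensional complex representations of \(G\). A \emph{natural operator} \(D:V\to W\) is a \(G\)-equivariant expression that is linear in the covariant derivatives \(\nabla^ju\) of a \(V\)-valued field and polynomial in the covariant derivatives \(\nabla^jR\) of the curvature.

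Choose \(G\)-invariant integer gradings of \(V\) and \(W\). Give \(\nabla^jR\) weight \(j+2\), and give \(\nabla^ju\) weight \(j+w\) on the summand of degree \(w\). We require that the component of \(Du\) of degree \(w\) contain only terms of weight at most \(w\). Its curvature-free terms of weight \(w\) form the principal symbol. We call \(D\) \emph{elliptic} if this symbol is injective at all real \(\xi\ne0\), and \emph{homogeneous} if no terms of lower weight occur. Overdetermined systems and systems of mixed order are thus allowed, and no self-adjointness is assumed.

\begin{theorem}[Generic nullity]\label{thm:main}
Let \(D\) be a natural elliptic operator. There are a constant \(C\) and an integer invariant \(\tau_D\) of closed manifolds such that, for every closed \(M\),
\begin{equation}\label{eq:main}
 \tau_D(M)\le\dim\ker D_g\le\tau_D(M)+C .
\end{equation}
The first inequality holds for all metrics \(g\), and the second holds on a \(C^\infty\)-open dense set. The invariant has the following properties.
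\begin{enumerate}
\item If a map \(M'\to M\) of degree one induces an isomorphism of real cohomology that preserves the Pontryagin classes, then \(\tau_D(M')=\tau_D(M)\).
\item In terms of the Betti and Pontryagin numbers,
\[
 \tau_D(M)\le C\Bigl(\sum_kb_k(M)+\sum_I|p_I[M]|\Bigr).
\]
\item On manifolds whose real Pontryagin classes vanish in degrees below \(n\), the invariant \(\tau_D\) is the maximum of finitely many fixed linear forms in the Betti and Pontryagin numbers.
\end{enumerate}
\end{theorem}

Write \(\nu_D(M)=\min_g\dim\ker D_g\).

\begin{corollary}\label{cor:main}
Up to an error bounded in terms of \(D\) alone, \(\nu_D\) is invariant under orientation-preserving homeomorphisms. Up to such an error, it is an integer multiple of \(b_1\) when \(n=3\), and a convex piecewise linear function of \((b_1,b_2^+,b_2^-)\) when \(n=4\). In every dimension it is bounded on rational homology spheres.
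\end{corollary}

The constant in \eqref{eq:main} cannot be omitted. Some exotic spheres carry harmonic spinors for every metric \cite{Hitchin}, whereas the round sphere has none. We do not determine the bounded error in general. For the operators that motivated the question we obtain sharp statements.

\begin{theorem}[Strong regularity of all natural detours]\label{thm:detour}
Let \(M\) be a closed manifold.
\begin{enumerate}
\item Let \(P\) be a homogeneous natural operator on functions with principal part \(\Delta^m\). Then \(\dim\ker P_g\le1\) on an open dense set of metrics.
\item Let \(1\le k<n/2\), and let \(Q\) be a homogeneous natural operator on \(k\)-forms with principal part \((d\delta)^m\) on closed forms. Then \(\ker(\delta_gQ_gd)=\ker d\) on an open dense set of metrics.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:hodge}
For the metrics in Theorem~\ref{thm:detour}(2), each de Rham class of degree \(k\) contains exactly one form \(e\) with \(\delta_gQ_ge=0\).
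\end{corollary}

When \(n\) is even and \(Q\) is the Branson--Gover operator, Theorem~\ref{thm:detour}(2) is the main theorem of \cite{CKL}. The proof given there computes a metric Hessian from the ambient construction. Theorem~\ref{thm:detour} shows that the conclusion depends neither on conformal invariance nor on the values of the curvature coefficients. Proposition~\ref{prop:irreducible} gives a further sharp result, for operators without natural subsystems.

Metric perturbations of harmonic spinors were studied by Maier \cite{Maier} in low dimensions, and the general case was settled by surgery in \cite{ADH}. A perturbation argument needs to know that certain products of kernel and cokernel elements do not vanish. This is Petri's condition, developed by Wendl \cite{Wendl} and by Doan and Walpuski \cite{DW}. Morozov and Shelukhin \cite{MS} verify Wendl's symbol criterion for the Laplacian and show that it fails for the bi-Laplacian. For natural operators Petri's condition can fail at every metric, as harmonic forms show. Our task is to describe all such failures.

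Two ideas in the proof have earlier sources. The motion of a solution through a Green operator is central in \cite{CKL}, and \eqref{eq:ell} below is its full symbol. The study of a differential variety through its linearization follows the jet space method of Pillay and Ziegler \cite{PZ}.

\subsection*{Proof strategy}
We regard a natural linear system as a module over the algebra of curvature polynomials. In Section~\ref{sec:modules} we show that the elliptic systems which impose no condition on the metric form an abelian category of finite length. The compatibility complex of such a system has topological cohomology in degrees at least two. The index theorem then bounds its number of solutions from below, with a defect coming from degree one. We define \(\tau_D\) as the best of these bounds over all subsystems of \(Du=0\).

If the nullity is locally constant, the stress tensor of a solution and an adjoint solution vanishes. This is a quadratic differential relation. Theorem~\ref{thm:independence} converts it into linear relations when the metric satisfies no algebraic differential equation. Section~\ref{sec:stress} deduces that the adjoint solution is then essentially a natural linear expression in the given solutions. Section~\ref{sec:generic} uses this to bound the defect. The two local results on which the argument rests are proved in Section~\ref{sec:jets}.

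\section{Preliminaries}\label{sec:prelim}

\subsection{Natural modules and notation}
Let \(\cB\) be the algebra of complex polynomials in the components of \(R,\nabla R,\ldots\) in an orthonormal frame, modulo those that vanish for all metrics. Taylor expansion in normal coordinates shows that \(\cB\) is a polynomial algebra \cite{Epstein}. It is graded by weight, with finite-dimensional pieces. Its augmentation ideal \(\cB_+\) begins in weight two.

A \emph{natural module} is a \(\cB\)-module with a compatible locally finite \(G\)-action and an equivariant family of operators \(\nabla_1,\ldots,\nabla_n\) satisfying the Leibniz rule and the Ricci identity. Examples are \(\cB\) and the algebra \(\Gamma_g\) of smooth \(G\)-finite functions on the principal \(G\)-bundle of frames of \((M,g)\). Tensor and symmetric products of natural modules are taken over \(\cB\).

Put \(S=\C[\xi_1,\ldots,\xi_n]\) and \(q=\sum\xi_a^2\). The expressions linear in the jets of a \(V\)-valued field form a natural module \(F(V)\), filtered by weight. Symmetrized derivatives identify it with \(\cB\otimes S\otimes V^*\) as a \(\cB\)-module. We have \(\Hom(F(V),X)=(X\otimes_\C V)^G\). Hence \(F(V)\) is projective, and morphisms \(F(V)\to\Gamma_g\) are \(V\)-valued fields. A natural operator \(D:V\to W\) is a morphism \(F(W)\to F(V)\). Its formal transpose is a natural operator \(D^t:W^*\to V^*\).

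The \emph{flat limit} of \(X\) is the equivariant \(S\)-module \(X^\flat=X/\cB_+X\), on which \(\xi_a\) acts as \(\nabla_a\). All nonzero orbits of \(SO(n,\C)\) in \(\C^n\) have dimension \(n-1\). Therefore a finitely generated equivariant \(S\)-module is finite-dimensional if its support has codimension at least two. If it is graded and torsion, it is killed by a power of \(q\).

Call \(P:V\to V\) \emph{standard} if its principal symbol is diagonal, with powers of \(q\) as entries. Division by \(P\) shows that its cokernel \(\cP\) is a filtered free \(\cB\)-module. An \emph{elliptic module} is a quotient of some \(\cP\) that has no \(\cB\)-torsion. For example, \(\cB\) is elliptic because \(\Delta1=0\).

If \(D\) is elliptic, the cokernel of its principal symbol is killed by a power of \(q\). Thus \(D'D\) is standard for some natural \(D'\). It follows that
\[
 X(D)=\operatorname{coker}\bigl(F(W)\to F(V)\bigr)\big/(\cB\text{-torsion})
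\]
is elliptic. Its elliptic quotients are the subsystems mentioned in the introduction.

The de Rham complex gives a projective resolution \(\mathsf K=F(\Lambda^\bullet)\) of \(\cB\), since its flat limit is the Koszul complex. So \(\Ext^p(\cB,\Gamma_g)=H^p(M;\C)\), and \(\Ext^p(\cB,\cB)\) is the cohomology of the complex \(\Om_{\rm nat}\) of natural forms. We use the following theorem of Gilkey \cite{Gilkey}, also called the covariant Poincar\'e lemma; see \cite{BDK} and \cite[Section 7]{BBH}. \emph{A closed natural form of degree less than \(n\) is a polynomial in the Pontryagin forms plus \(d\) of a natural form.} Pontryagin numbers are linearly independent, so the map
\begin{equation}\label{eq:gilkey}
 \Pi=\C[p_i:4i\le n]\longrightarrow H^\bullet(\Om_{\rm nat})
\end{equation}
is bijective in degrees below \(n\) and injective in degree \(n\).

\subsection{Transcendental metrics}
A real-analytic metric is \emph{transcendental} if some analytic coordinate ball carries an analytic orthonormal coframe \(\vartheta\) for which the functions \(\partial^\alpha\vartheta^a_i\) are algebraically independent over \(\C\).

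\begin{lemma}\label{lem:dense}
Transcendental metrics are dense on every closed manifold.
\end{lemma}
\begin{proof}
Analytic metrics are dense. Fix one, an analytic orthonormal coframe \(\vartheta_0\) on a coordinate ball, and distinct points \(x_1,x_2,\ldots\) of the ball. Let \(h\) range over the Banach space \(e^{-\nabla^*\nabla}L^2\) of real endomorphism fields. This space consists of analytic fields and is dense in \(C^\infty\). If \(\mu_1,\ldots,\mu_r\) are distinct monomials in the jets of \((1+h)\vartheta_0\), then \(\det(\mu_i(x_j))\) is a continuous polynomial in \(h\). It is nonzero, because finite jets at finitely many points can be prescribed. By Baire's theorem there are arbitrarily small \(h\) for which none of these countably many determinants vanishes.
\end{proof}

For transcendental \(g\), a nonzero element of \(\cB\) is a nonzero analytic function on the frame bundle. Hence \(\Gamma_g\) has no \(\cB\)-torsion, and \(\ker D_g=\Hom(X(D),\Gamma_g)\). The image of an elliptic module in \(\Gamma_g\) is elliptic. It consists of analytic functions by elliptic regularity \cite[Chapter 6]{Morrey}.

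\section{Elliptic modules and the topological lower bound}\label{sec:modules}

\subsection{Structure of elliptic modules}
The next proposition, proved in Section~\ref{sec:basis}, allows us to study subsystems through their flat limits.

\begin{proposition}\label{prop:basis}
Every elliptic module \(X\) has a subspace \(X^\circ\) with the following properties.
\begin{enumerate}
\item Multiplication \(\cB\otimes_\C X^\circ\to X\) is a filtered isomorphism, for the filtration induced by any presentation \(\cP\to X\).
\item Every morphism \(X\to Y\) of elliptic modules maps \(X^\circ\) into \(Y^\circ\).
\item If \(X\) is graded by weight, then so is \(X^\circ\).
\end{enumerate}
\end{proposition}

In particular, a submodule \(N\subset X\) with torsion-free quotient equals \(\cB\otimes(N\cap X^\circ)\). It is therefore determined by \(N^\flat\subset X^\flat\).

\begin{lemma}\label{lem:resolution}
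Kernels and cokernels of morphisms of elliptic modules are elliptic, and \(X\mapsto X^\flat\) is exact and faithful. A presentation \(F(V_0)\to\cP\to X\) extends to a finite resolution \(F(V_\bullet)\to X\) whose operators
\begin{equation}\label{eq:complex}
 V_0\xrightarrow{D_0}V_1\xrightarrow{D_1}V_2\longrightarrow\cdots
\end{equation}
have an exact principal symbol sequence at every real \(\xi\ne0\).
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:basis}, a morphism is the \(\cB\)-linear extension of a linear map \(X^\circ\to Y^\circ\). This gives the statements about cokernels and flat limits. The kernel \(N\) is filtered free, and \(\gr N^\flat\subset\gr X^\flat\) is finitely generated and killed by some \(q^r\). Lift an invariant space of homogeneous generators equivariantly. By graded Nakayama this gives a strict surjection \(F(V)\to N\). Its kernel is filtered free, and the graded flat limit of the kernel is the syzygy module of the generators. Lifting the syzygies \(q^rV^*\) gives a standard operator, so \(N\) is elliptic.

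Repeated use of the same construction lifts a graded equivariant free resolution of \(\gr X^\flat\). By Hilbert's syzygy theorem this resolution can be taken finite. Its fibres are exact away from the null cone \(q=0\).
\end{proof}

\begin{lemma}\label{lem:finite}
If \(X\) is elliptic and \(\dim X^\flat=r<\infty\), then \(X\cong\cB^r\).
\end{lemma}
\begin{proof}
Lift \(X^\flat\) to \(X\), preserving the filtration and the \(G\)-action. In the resulting basis the operators \(\nabla_a\) define a natural connection, which is flat for every metric by the Ricci identity. For a coframe on \(\mathbb R^n\), consider the matrix of its parallel transport between two fixed points \(x,x'\). A change of coframe in a small ball avoiding \(x,x'\) does not alter this matrix, since the path can avoid the ball. By a partition of unity, the matrix is constant along any compactly supported path of coframes that is fixed near \(x\) and \(x'\).

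Pull back the Euclidean coframe by a compactly supported isotopy that is trivial near \(x\) and is a rotation \(\gamma_t\) about \(x'\) near \(x'\). Then rotate the frame in a neighborhood of \(x'\) to restore the original coframe near that point. By naturality the transport matrix is multiplied by the action of \(\gamma_t^{\pm1}\). Hence \(G\) acts trivially on \(X^\flat\).

Since \(\cB\) has no elements of weight one, \(G\) acts trivially on the two lowest steps of the filtration of \(X\). An element of the lowest step is therefore killed by \(\nabla\), and it generates a copy of \(\cB\). By induction \(X\) is an iterated extension of copies of \(\cB\). Finally \(\Ext^1(\cB,\cB)=0\) by \eqref{eq:gilkey}.
\end{proof}

\begin{lemma}\label{lem:length}
Elliptic modules have finite length, and \(\dim\Hom(X,Y)\le\len X\cdot\len Y\). Every \(G\)-isotypic component of \(X^\flat\) is finite-dimensional.
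\end{lemma}
\begin{proof}
An isotypic component of \(\gr X^\flat\) is finite over \(S^G=\C[q]\) and is killed by a power of \(q\). This proves the last assertion. Also \(X^\flat\) is finite over \(\C[\xi_2,\ldots,\xi_n]\). Its rank over this ring plus \(\dim(X^\flat)^G\) is additive in exact sequences. If the rank is zero, then \(X^\flat\) is finite-dimensional. So this sum is positive for \(X\ne0\), by Lemma~\ref{lem:finite}, and it bounds the length. Morphism spaces are finite-dimensional by faithfulness, and Schur's lemma gives the estimate.
\end{proof}

Lengths and composition factors always refer to the category of elliptic modules.

\subsection{The lower bound}
Let \(Y\) be elliptic, with resolution \eqref{eq:complex}. The transposed operators make \(C^\bullet=F(V_\bullet^*)\) a complex. Its cohomology modules \(Y^{(j)}\) are independent of the resolution, and they have long exact sequences in \(Y\). Put \(Y^\dagger=Y^{(1)}\).

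\begin{lemma}\label{lem:dual}
Each \(Y^{(j)}\) is elliptic, with flat limit \(\Ext_S^j(Y^\flat,S)\) up to the substitution \(\xi\mapsto-\xi\). It vanishes unless \(1\le j\le n\), and \(Y^{(j)}\cong\cB^{r_j}\) for \(j\ge2\).
\end{lemma}
\begin{proof}
For the cokernel \(\cP\) of a standard operator \(P\), only \(\cP^{(1)}\) is nonzero. It is the cokernel of the standard operator \(P^t\). By Lemma~\ref{lem:resolution}, \(Y\) has a resolution \(\cP_\bullet\) by such modules. Then \(Y^{(j+1)}=H^j(\cP_\bullet^{(1)})\) is elliptic. The terms and the cohomology of the bounded complex \(C^\bullet\) are thus free over \(\cB\), so its cohomology commutes with the flat limit. For \(j\ge2\) the support of \(\Ext^j_S\) has codimension at least two, and Lemma~\ref{lem:finite} applies.
\end{proof}

A solution of \(D_0^tv=0\) is a morphism \(C^1\to\Gamma_g\) that kills the image of \(C^0\). It induces a morphism
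\[
 f_v:Y^\dagger\longrightarrow\Gamma_g,
\]
which we call its \emph{field strength}. For closed \(M\), let \(\epsilon(Y,g)\) be the dimension of the space of field strengths of global solutions.

After reduction of orders, \eqref{eq:complex} is an elliptic complex with a \(G\)-equivariant symbol. Its index \(\ind(Y,M)\) is therefore a universal linear combination of the Euler characteristic and the Pontryagin numbers \cite[Section 2]{AS}. Its cohomology is \(\Ext^\bullet(Y,\Gamma_g)\), so the index is additive in \(Y\).

\begin{proposition}\label{prop:lower}
For every metric on a closed manifold \(M\),
\[
 \dim\Hom(Y,\Gamma_g)=\tau(Y,M)+\epsilon(Y,g),\qquad
 \tau(Y,M)=\ind(Y,M)+\sum_{i\ge1}(-1)^{i+1}t_i .
\]
The integers \(t_i\) are independent of \(g\), and have the invariance in Theorem~\ref{thm:main}(1). They satisfy \(0\le t_i\le\sum_{j\ge2}r_jb_{j-i}(M)\). The upper bound is attained if the real Pontryagin classes vanish in degrees below \(n\).
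\end{proposition}
\begin{proof}
Work in the derived category of natural modules, and let \(H^i\) be the cohomology of \eqref{eq:complex} on \(M\). Elliptic duality gives \((H^i)^*=\Hom(C^\bullet,\Gamma_g[-i])\). Let \(C'\) be the truncation of \(C^\bullet\) to cohomological degrees at least two, and set \(t_i=\dim\Hom(C',\Gamma_g[-i])\). The triangle \(Y^\dagger[-1]\to C^\bullet\to C'\) gives \(\dim H^i=t_i\) for \(i\ge2\). It also gives an exact sequence
\[
 0\longrightarrow\Hom(C',\Gamma_g[-1])\longrightarrow(H^1)^*
 \xrightarrow{\,v\mapsto f_v\,}\Hom(Y^\dagger,\Gamma_g).
\]
Thus \(\dim H^1=t_1+\epsilon(Y,g)\), which proves the formula.

We claim that \(C'\) is isomorphic to \(\bigoplus_{j=2}^n\mathsf K[-j]^{r_j}\) with a differential \(d+\Phi\). Here the component of \(\Phi\) from the \(j\)th summand to the \(i\)th vanishes unless \(i<j\). It is exterior multiplication by a matrix over \(\Pi\) of degree \(j-i+1\), and \(\Phi^2=0\) over \(\Pi\).

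Suppose that the part of \(C'\) in degrees below \(j\) has this form. Exterior multiplication is a quasi-isomorphism from \(\Om_{\rm nat}\) to the endomorphism complex of \(\mathsf K\). Hence the next cohomology module is attached by a cocycle \((\phi_i)_{2\le i<j}\), where \(\phi_i\) is a matrix of natural forms of degree \(j-i+1<n\). Argue by descending induction on \(i\). The cocycle equation equates \(d\phi_i\) with a matrix over \(\Pi\) of degree at most \(n\). By \eqref{eq:gilkey} this matrix is zero, and a coboundary moves \(\phi_i\) into \(\Pi\) without changing the components already treated. This proves the claim.

The \(t_i\) are therefore dimensions of cohomology groups of \(\bigoplus_j\Om^\bullet(M)[j]^{r_j}\), with \(d\) twisted by \(\Phi\) evaluated on the Pontryagin forms. Filtering by \(j\) gives the upper bound. It also shows that pullback by a real cohomology isomorphism preserves the twisted cohomology. Two cohomologous systems of closed forms are the restrictions of one system on \(M\times[0,1]\), so they give the same twisted cohomology. The remaining assertions follow.
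\end{proof}

\section{Algebraic independence and the stress tensor}\label{sec:stress}

The results of this section are local, and \(M\) need not be closed. The following theorem is proved in Section~\ref{sec:independence}.

\begin{theorem}[Algebraic independence]\label{thm:independence}
Let \(g\) be transcendental, and let \(U\subset\Gamma_g\) be an elliptic module containing \(1\). If \(1,x_1,x_2,\ldots\) is a basis of \(U^\circ\), then the functions \(x_i\) are algebraically independent over \(\cB\). In particular, multiplication \(\Sym^2U\to\Gamma_g\) is injective.
\end{theorem}

We vary the metric by replacing the coframe \(\vartheta\) with \((1+th)\vartheta\), for an endomorphism field \(h\). The principal bundle and the components of all fields are kept fixed. For an elliptic module \(Y\) with resolution \eqref{eq:complex}, define the \emph{stress tensor} by
\[
 \int\langle v,\dot D_{0,h}u\rangle\,dV_g=\int\langle T(u,v),h\rangle\,dV_g
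\]
for all compactly supported \(h\). Its components lie in \(F(V_0)\otimes F(V_1^*)\). Differentiating \(D_1D_0=0\) shows that \(T(u,D_1^tw)\) is a natural bilinear expression in \(D_0u\) and \(w\). Since \(Y\) is free over \(\cB\), the components of \(T\) therefore define elements of \(Y\otimes Y^\dagger\). When \(D_0u=0\) and \(D_0^tv=0\), we recover \(T(u,v)\) by applying \(u\otimes f_v\) and multiplying.

At a flat metric, naturality under the flow of a vector field \(\zeta\) gives
\begin{equation}\label{eq:noether}
 \dot D_{0,h}u=\zeta\cdot\partial(D_0u)-D_0(\zeta\cdot\partial u),
 \qquad h=\partial\zeta .
\end{equation}

\begin{lemma}\label{lem:nondegenerate}
Let \(Z\) be an elliptic quotient of \(Y^\dagger\). If \(T\) vanishes in \(Y\otimes Z\), then \(Z\) has finite rank over \(\cB\).
\end{lemma}
\begin{proof}
Pass to flat limits. Use the variable \(\xi\) for \(u=u_0e^{\xi\cdot x}\), and \(\eta\) for \(v=v_0e^{-\eta\cdot x}\). Then \(T\) is a polynomial matrix \(T(\xi,\eta)[h]\), linear in \(h\), and \(Z^\flat=\ker D_1(\eta)/\Lambda\) for a submodule \(\Lambda\supset\im D_0(\eta)\). The hypothesis says that
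\[
 T[h]=a[h]\,D_0(\xi)+b[h],
\]
where \(a,b\) are polynomial in \((\xi,\eta)\) and linear in \(h\), and the columns of \(b\) lie in \(\C[\xi]\otimes\Lambda\). For \(z\in\C^n\) and \(h=z\otimes(\eta-\xi)\), equation \eqref{eq:noether} reads \(T[h]=(z\cdot\xi)(D_0(\xi)-D_0(\eta))\). Hence the matrix
\[
 (z\cdot\xi-a[h])D_0(\xi)=(z\cdot\xi)D_0(\eta)+b[h]
\]
has columns in \(\C[\xi]\otimes\Lambda\).

Let \(y\in\ker D_1\) be a polynomial vector. Since \((Y^\dagger)^\flat\) is torsion, \(y=D_0y'\) for a rational vector \(y'\). Thus \((z\cdot\xi-a[h])y(\xi)\) lies in \(\C(\xi)\otimes\Lambda\). It is polynomial, so it lies in \(\C[\xi]\otimes\Lambda\). Setting \(\xi=\eta\) makes \(h\) vanish and gives \((z\cdot\eta)y\in\Lambda\). All linear forms therefore kill the finitely generated module \(Z^\flat\).
\end{proof}

\begin{proposition}\label{prop:petri}
Let \(g\) be transcendental, and let \(u_1,\ldots,u_s:Y\to\Gamma_g\) be jointly injective. Suppose that \(D_0^tv=0\) and \(T(u_i,v)=0\) for all \(i\). Put
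\[
 U=\cB+\sum_iu_i(Y),\qquad U'=U+f_v(Y^\dagger).
\]
Then \((u_i\otimes f_v)T\) vanishes in \(\Sym^2U'\), and \(U'/U\) has finite rank.
\end{proposition}
\begin{proof}
The first assertion is Theorem~\ref{thm:independence}. By Proposition~\ref{prop:basis}, \(U\) has a free \(\cB\)-module complement in \(U'\). Taking the mixed component in \(\Sym^2U'\) shows that \((u_i\otimes f_v)T\) vanishes in \(U\otimes(U'/U)\). Since \(Y\to U^s\) is injective and \(U'/U\) is free, \(T\) vanishes in \(Y\otimes(U'/U)\). Apply Lemma~\ref{lem:nondegenerate}.
\end{proof}

\section{Generic nullity and strong regularity}\label{sec:generic}

An elliptic operator defines a semi-Fredholm family between fixed Sobolev spaces, depending smoothly on the coframe. Its nullity is upper semicontinuous, and hence locally constant on an open dense set. On that set its kernel varies smoothly. An upper bound on the nullity is an open condition, so only density needs proof below.

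\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put \(X=X(D)\), and define
\[
 \tau_D(M)=\max_Y\tau(Y,M),
\]
where \(Y\) runs over the elliptic quotients of \(X\), including zero. The composition factors of \(Y\) occur among those of \(X\). By additivity, only finitely many characteristic numbers \(\ind(Y,\cdot)\) arise. By the long exact sequences, the lengths of all \(Y^{(j)}\) are bounded in terms of \(X\). Proposition~\ref{prop:lower} now gives (1)--(3). It also gives the lower bound in \eqref{eq:main}, since \(\Hom(Y,\Gamma_g)\subset\ker D_g\).

For the upper bound we first fix a finite-dimensional space of equations. For each composition factor of \(X\), choose an irreducible representation occurring in its flat limit. By Lemma~\ref{lem:length}, the chosen isotypic components of \(X^\flat\) are finite-dimensional. Let \(\cV\) be a step of the weight filtration of \(F(V)\) whose image contains them, and which contains the components of \(D\). This space is independent of \(M\). For a metric \(\gamma\), consider the evaluation map
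\[
 \beta_\gamma:\cV\longrightarrow\Hom_\C(\ker D_\gamma,\Gamma_\gamma).
\]
On an open dense set, both \(\dim\ker D_\gamma\) and the rank of \(\beta_\gamma\) are locally constant. By Lemma~\ref{lem:dense} it suffices to treat a transcendental metric \(g\) in this set.

Let \(N\subset F(V)\) be the annihilator of \(\ker D_g\), and put \(Y=F(V)/N\). Then \(Y\) is an elliptic quotient of \(X\), and \(\ker D_g=\Hom(Y,\Gamma_g)\). We must bound \(\epsilon(Y,g)\). Take a resolution of \(Y\) with \(V_0=V\).

Let \(N'\) be the smallest submodule with torsion-free quotient that contains \(\ker\beta_g=N\cap\cV\). Then \(N'\) contains the components of \(D\), and \(N/N'\) is an elliptic subquotient of \(X\). By Proposition~\ref{prop:basis}, every vector of a chosen type in \(\ker(X^\flat\to Y^\flat)\) lifts to \(N\cap\cV\). So no chosen type occurs in \((N/N')^\flat\), and \(N'=N\).

Extend each \(u\in\ker D_g\) to a family of solutions along the variation \(h\). As \(\beta\) has constant rank, its derivative maps \(\ker\beta_g\) into \(\im\beta_g\). This restriction is linear in \(h\). It therefore vanishes on a space of complexified variations of codimension at most \(c=(\dim\cV)^2\). For such \(h\), the morphism
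\[
 u+t\dot u:F(V)\longrightarrow\Gamma_g[t]/(t^2)
\]
kills \(\ker\beta_g\), where the target has the module structure of the varied coframe. The target is an extension of \(\Gamma_g\) by itself, so it has no \(\cB\)-torsion. Hence the morphism kills \(N\), which means that \(D_0\dot u+\dot D_{0,h}u=0\). Thus \(\int\langle T(u,v),h\rangle=0\) whenever \(D_0^tv=0\). For fixed \(u\), the map \(v\mapsto T(u,v)\) on these solutions consequently has rank at most \(c\).

Choose jointly injective \(u_1,\ldots,u_s:Y\to\Gamma_g\) with \(s\le\len X\). The solutions \(v\) with \(T(u_i,v)=0\) for all \(i\) have codimension at most \(sc\). Let \(Y_1\subset Y^\dagger\) be the smallest elliptic submodule with a quotient of finite rank. For these \(v\), Proposition~\ref{prop:petri} gives \(f_v(Y_1)\subset U\). The module \(U\) is independent of \(v\) and has length at most \(1+(\len X)^2\). Since \(M\) is connected, \(\Hom(\cB,\Gamma_g)=\C\). Lemmas~\ref{lem:finite} and~\ref{lem:length} give
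\begin{align*}
 \epsilon(Y,g)&\le sc+\dim\Hom(Y_1,U)+\dim\Hom(Y^\dagger/Y_1,\Gamma_g)\\
 &\le sc+\len Y^\dagger\cdot(\len U+1).
\end{align*}
The last expression is bounded in terms of \(D\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We have \(\tau_D\le\nu_D\le\tau_D+C\). Homeomorphisms preserve real Pontryagin classes \cite{Novikov}, so (1) gives the first statement. The others follow from (2), (3), and the signature theorem.
\end{proof}

Call a determined elliptic operator \(D\) \emph{irreducible} if \(X(D)\) and \(X(D^t)\) have length one.

\begin{proposition}\label{prop:irreducible}
Let \(D\) be irreducible and \(M\) closed. On an open dense set of metrics, \(D_g\) is injective, or surjective, or has one-dimensional kernel and cokernel. The last case requires \(X(D)\cong X(D^t)\).
\end{proposition}
\begin{proof}
The principal symbol defines an injective map of free \(S\)-modules. So \(0\to F(W)\to F(V)\) resolves \(X=X(D)\), and \(X^\dagger=X(D^t)\). Both modules have infinite rank. Let \(g\) be transcendental with locally constant nullity, and suppose that \(0\ne u\in\ker D_g\) and \(0\ne v\in\ker D_g^t\). Then \(T(u,v)=0\). By Proposition~\ref{prop:petri}, the simple module \(f_v(X^\dagger)\) lies in \(\cB\oplus u(X)\), so it equals \(u(X)\). This holds for all such \(u\) and \(v\), and Schur's lemma applies.
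\end{proof}

\subsection{Subsystems of a detour operator}
The case \(k=1\) of Theorem~\ref{thm:detour}(2) follows from (1), since constants lie in the kernel. We treat (1) and the case \(2\le k<n/2\) of (2) together.

For \(1\le l<n\), let \(\cZ^l\) be the module of closed \(l\)-forms, that is, the cokernel of the map \(F(\Lambda^{l+1})\to F(\Lambda^l)\) given by \(d\). It is graded and free over \(\cB\). Its flat limit \(Z^l\) is the \(l\)th Koszul syzygy of \(\C\). Thus \(Z^l\) is torsion-free of rank \(\binom{n-1}{l-1}\), has depth \(l\), and is locally free away from the origin.

In the scalar case put \(\cZ=F(\C)\) and \(X=X(P)\). In the form case put \(\cZ=\cZ^k\) and \(X=X((d,\delta Q))\). The unknown \(u\) is a function or a closed \(k\)-form, respectively.

\begin{lemma}\label{lem:subsystems}
The elliptic quotients of \(X\) form a finite chain. Each is defined in \(\cZ\) by one homogeneous natural equation \(Eu=0\), of one of the following types.
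\begin{center}
\begin{tabular}{@{}lllll@{}}
Type & \(u\) & Flat form of \(Eu\) & Values of \(E\) & \(f\)\\[2pt]
I & closed form & \(\Delta^j\delta u\) & coclosed \((k-1)\)-forms & \(dw\)\\
II & closed form & \(\Delta^ju\) & closed \(k\)-forms & \(\delta w\)\\
III & function & \(\Delta^ju\) & functions & \(w\)\\
IV & function & \(d\Delta^ju\) & closed \(1\)-forms & \(\delta w\)
\end{tabular}
\end{center}
If \(Y\) is the quotient and \(w\) is the field paired with \(Eu\), then \(Y^\dagger\) is graded and is generated by the components of the expression \(f\) in the last column.
\end{lemma}
\begin{proof}
Write \(Y=\cZ/N\). The largest finite-dimensional submodule of \(Y^\flat\) is dual to \(\Ext^n_S(Y^\flat,S)\). By Lemma~\ref{lem:dual}, \(G\) acts trivially on it.

In the scalar case, \(N^\flat\) is an invariant ideal containing \(q^m\). Write it as \(q^jI\) with \(I\not\subset(q)\). Then \(S/I\) is finite-dimensional and embeds in \(Y^\flat\). So \(I=S\) or \(I=(\xi_1,\ldots,\xi_n)\cong Z^1\).

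In the form case, \(Z^k\) has no invariant vector, because \(\Lambda^{k-1}\C^{n-1}\) has no \(SO(n-1)\)-invariant vector. Hence \(Y^\flat\) has no nonzero finite-dimensional submodule. Let \(Z_{2j}\) and \(Z_{2j+1}\) be the submodules of \(Z^k\) generated by \(\Delta^ju\) and \(\Delta^j\delta u\). They decrease, and \(qZ_s\subset Z_{s+1}\). Comparing ranks gives \(Z_s\cong Z^l\), where \(l=k\) for even \(s\) and \(l=n-k+1\) for odd \(s\).

At a null vector \(\xi\ne0\), the fibre of \(Z^l\) is dual to \(\Lambda^{l-1}(\C^n/\xi)\). Under the stabilizer of \(\xi\), this is a nonsplit extension with factors \(\Lambda^{k-1}\C^{n-2}\) and \(\Lambda^{k-2}\C^{n-2}\). Both are irreducible since \(k<n/2\). So the fibre has exactly one nonzero proper invariant subspace, which is the image of \(Z_{s+1}\).

Work away from the origin, and suppose that \(N^\flat\subset Z_s\). If \(N^\flat\) maps onto the fibre at a null vector, it equals \(Z_s\) by Nakayama's lemma. Otherwise it maps to zero in \(Z_s/Z_{s+1}\), which is a vector bundle on the punctured null cone. Since \(N^\flat\supset Z_{2m+1}\), it agrees away from the origin with some \(Z_s\), where \(s\le2m+1\). The absence of finite-dimensional submodules in \(Y^\flat\) gives \(Z_s\subset N^\flat\). Equality holds because \(Z_s\) has depth at least two.

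In both cases \(N^\flat\) belongs to a finite chain of graded submodules. By Proposition~\ref{prop:basis}, so does \(N\). Lift the generator of \(N^\flat\) to a homogeneous equivariant \(E\) in \(N\). The flat identity \(dE=0\) or \(\delta E=0\) persists, because \(N\) is graded free and \(\cB\) vanishes in weight one. Thus \(N\) is isomorphic to \(\cZ^l\) or \(F(\C)\). A mapping cone gives a homogeneous resolution of \(Y\), with \(D_0=(d,E)\) in the form case and \(D_0=E\) in the scalar case.

Finally \(\Ext^1_S(\cZ^\flat,S)=0\), so \((Y^\dagger)^\flat\) is a quotient of \(\Hom_S(N^\flat,S)\). Exactness of the Koszul complex shows that this module is generated by \(f\). Graded Nakayama gives the same for \(Y^\dagger\).
\end{proof}

\subsection{Proof of strong regularity}

\begin{proof}[Proof of Theorem~\ref{thm:detour}]
Let \(\mathcal S\) be the space of functions in the scalar case, and the space of exact \(k\)-forms in the form case. Each operator \(E\) of Lemma~\ref{lem:subsystems} maps \(\mathcal S\) to the space listed in the table. These spaces are independent of the metric, once we apply the Hodge star in type I. The operator \(E\) differs by lower order terms from the flat formula written with the Hodge Laplacian. Hence it is Fredholm, of index \(-b_{k-1}\), \(-b_k\), \(0\), \(1-b_1\) in the four types. Choose a transcendental \(g\) near which all these finitely many operators have constant nullity.

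Let \(K\) be the kernel of \(P_g\) or \(\delta_gQ_g\) on \(\mathcal S\). Assume that \(\dim K\ge2\) in the scalar case, or that \(K\ne0\) in the form case. Choose \(u\in K\) for which \(Y=u(X)\) is largest in the chain. Then \(u\) is injective on \(Y\), and \(K\) is the kernel on \(\mathcal S\) of the corresponding \(E\). By the index count, the cokernel of \(E\) is larger than the space of harmonic forms in its target. So some smooth \(w\) annihilating \(E\mathcal S\) has \(f\ne0\), and has \(f\) nonconstant in the scalar case.

In the form case \(E^tw\) is coclosed. On any ball we can therefore complete \(w\) to a solution \(v=(v',w)\) of \(D_0^tv=0\). In the scalar case take \(v=w\). In particular \(f\) is analytic. Constant nullity gives \(\dot E_hu\in E\mathcal S\), and hence \(T(u,v)=0\). It makes no difference here whether forms or their frame components are held fixed, since the extra terms contain \(D_0u\) or \(D_0^tv\).

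Apply Proposition~\ref{prop:petri} on a ball where the jets of the coframe are independent. We obtain \(U'\supset Y\), containing the components of \(f\), such that \(T\) vanishes in \(\Sym^2U'\) and \(U'/Y\) has finite rank. By Lemma~\ref{lem:finite}, both \(G\) and \(\xi\) act trivially on \(U'^\flat/Y^\flat\). Hence \(f\) lies in \(Y^\flat\) in the form case, and \(df\) lies there in the scalar case. The classification of equivariant constant coefficient operators, with \(k<n/2\), gives a polynomial \(p\) such that, in \(U'^\flat\),
\begin{equation}\label{eq:p}
 f=p(\Delta)u\ \ \text{(I)},\qquad
 f=p(\Delta)\delta u\ \ \text{(II)},\qquad
 df=p(\Delta)du\ \ \text{(III, IV)}.
\end{equation}

We test the vanishing of \(T\) on the flat cylinder \(\mathbb R\times\mathbb T^{n-1}\), whose first two coordinates we call \(t,y\). Put \(r=j+1\) in type I, and \(r=j\) otherwise. Let \(\varphi=\phi(t)\cos y\) satisfy \(\Delta^r\varphi=0\), and set \(\psi=p(\Delta)\varphi\). With \(\beta\) a constant unit form of the appropriate degree in the remaining directions, define flat test fields \((u_*,w_*)\) in the four types by
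\[
 \bigl(d(\varphi\beta),\psi\beta\bigr),\quad
 (\varphi\,dt\wedge dy\wedge\beta,\ \psi\,dt\wedge dy\wedge\beta),\quad
 (\varphi,\psi),\quad(\varphi,\partial_y\psi\,dy).
\]
The field \(u_*\) is an \(S\)-linear map from \(Y^\flat\) to the functions \(a(t)\cos y+b(t)\sin y\). It extends to \(U'^\flat\), because \(\partial_y\) is invertible on these functions. By \eqref{eq:p}, the value of this extension on \(f\) is the field strength of \(w_*\). In the form case \(E^tw_*\) is coclosed with nonzero frequency in \(y\), so it is coexact. Thus \(w_*\) can be completed to a solution \(v_*\) of \(D_0^tv_*=0\). Since \(f\) generates \(Y^\dagger\), we conclude that \(T(u_*,v_*)=0\).

Let \(\chi(t)\) equal zero for \(t\le0\) and one for \(t\ge1\). Equation \eqref{eq:noether} with \(\zeta=\chi\partial_t\) gives \(\int\langle v_*,D_0(\chi\partial_tu_*)\rangle=0\). Changing \(\chi\partial_tu_*\) on a compact set does not affect this integral. Replace it with the test field built from \(\chi\partial_t\varphi\). In all four types the result is
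\begin{equation}\label{eq:flux}
 \int\psi\,\Delta^r(\chi\partial_t\varphi)=0 .
\end{equation}
Put \(J=1-\partial_t^2\). The form \(\omega(\phi_1,\phi_2)=\int\phi_1J^r(\chi\phi_2)\,dt\) on \(\ker J^r\) is the Lagrange form of a self-adjoint ordinary differential equation. It is nondegenerate, skew, and translation invariant. So \(\omega(p(J)\phi_1,\phi_2')\) is symmetric in \(\phi_1,\phi_2\), and it vanishes on the diagonal by \eqref{eq:flux}. Since \(\partial_t\) is invertible on \(\ker J^r\), we get \(p(J)=0\) there. Thus \(J^r\) divides \(p(J)\), and the right side of \eqref{eq:p} is zero in \(Y^\flat\).

The components of \(f\) and \(\nabla f\) lie in the two lowest weights of \(Y^\dagger\), and hence in \((Y^\dagger)^\circ\). By Proposition~\ref{prop:basis}, their images vanish in \(U'\) if they vanish in \(U'^\flat\). So on the ball \(f=0\) in the form case, and \(df=0\) in the scalar case. By analyticity this contradicts the choice of \(w\).
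\end{proof}

If \(P\) or \(Q\) does not involve the orientation, the proof also covers nonorientable \(M\). Indeed \(N\) is determined by \(N^\flat\), so it is \(O(n)\)-invariant, and \(E\) can be chosen \(O(n)\)-equivariant. One then uses twisted forms in type I.

\begin{proof}[Proof of Corollary~\ref{cor:hodge}]
The map \(\delta_gQ_g:d\Om^{k-1}\to\delta_g\Om^k\) has index zero and is injective, so it is bijective. For a closed form \(e_0\), there is thus exactly one exact form \(e_1\) with \(\delta_gQ_g(e_0+e_1)=0\).
\end{proof}

\section{Calculations in the jet algebra}\label{sec:jets}

It remains to prove Proposition~\ref{prop:basis} and Theorem~\ref{thm:independence}. We use only Section~\ref{sec:prelim}.

\subsection{The formal variation of a solution}
Let \(A\) be the algebra of polynomials in the jets \(\partial^\alpha\vartheta^a_i\) of a coframe and in \(1/\det\vartheta\). It has commuting total derivatives \(\partial_i\). Give \(\partial^\alpha\vartheta\) weight \(|\alpha|\), and let \(\Bbbk\) be the fraction field of \(A\).

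Let \(\mathcal G\) be the group of jets at the origin of coordinate changes fixing the origin, together with frame rotations equal to the identity there. It acts freely on jets of coframes. Normal coordinates with a radially parallel frame give a global slice. Hence
\[
 A=H\otimes_\C\cB ,
\]
where \(H\) is the coordinate ring of \(\mathcal G\), a localized polynomial ring. Let \(\pi:A\to\cB\) be restriction to the slice. For a natural module \(X\) and a differential \(A\)-algebra \(L\), the module \(X_L=L\otimes_\cB X\) is a module over the ring \(\cD_L=L[\partial_1,\ldots,\partial_n]\) of differential operators.

Now write \(q=g^{ij}\xi_i\xi_j\). Let \(\cE_L\supset\cD_L\) be the ring of formal symbols \(\sum_{j\le j_0}a_j\), where \(a_j\in L[\xi,q^{-1}]\) is homogeneous of degree \(j\). The product is
\[
 a\circ b=\sum_\alpha\frac1{\alpha!}\,\partial_\xi^\alpha a\;\partial^\alpha b .
\]
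If \(L\) is a field, \(\cE_L\) has no zero divisors. In orthonormal components of \(\xi\), fix a graded complement of \(\C[\xi]\) in \(\C[\xi,q^{-1}]\). This defines the \emph{polynomial part} of a symbol.

Fix a standard operator \(P\) with cokernel \(\cP\). A Neumann series inverts \(P\) over \(\cE_A\). The algebra \(\cR=\Sym_A\cP_A\) is generated by the jets of \(\vartheta\) and of a field \(u\) subject to \(Pu=0\). For a differential polynomial \(a\), let \(a_\vartheta\) and \(a_u\) be its linearizations, viewed as rows of differential operators. Define
\begin{equation}\label{eq:ell}
 \ell:\cR\longrightarrow\cE_\cR^{\,n^2},\qquad
 \ell(a)=a_\vartheta-a_u\circ P^{-1}\circ(Pu)_\vartheta .
\end{equation}
This is a derivation, and \(\ell(\partial_ia)=\partial_i\circ\ell(a)\). It is well defined because \(\ell(Pu)=0\). It preserves the degree in \(u\). It does not increase weight when \(\xi\) is given weight one.

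We obtain two kinds of derivations of \(\cR\) from \(\ell\). First, write the polynomial part of \(\ell(a)\) as \(\sum\ell_\alpha(a)\xi^\alpha\). A derivation \(\mathsf v\) of \(A\) has the \emph{lift}
\[
 \widehat{\mathsf v}(a)=\sum_\alpha\ell_\alpha(a)\,\mathsf v(\partial^\alpha\vartheta).
\]
Second, the variation of \(a\) under an infinitesimal coordinate change and frame rotation is a differential operator \(\kappa(a)\) in the parameters. We call its coefficients the \emph{gauge derivations}. They include the \(\partial_i\), the action of the Lie algebra of \(G\), and that of \(\mathcal G\). Naturality gives \((Pu)_\vartheta\circ\kappa(\vartheta)+P\circ\kappa(u)=0\), and therefore
\begin{equation}\label{eq:gauge}
 \kappa(a)=\ell(a)\circ\kappa(\vartheta).
\end{equation}

\begin{lemma}\label{lem:invariance}
Let \(I\subset\cR\) be a prime differential ideal with \(I\cap A=0\), and let \(L\) be the fraction field of \(\cR/I\). Then \(\ell\) descends to a map \(L\to\cE_L^{n^2}\). Lifts and gauge derivations act on \(L\) and on \(\cP_L\), and they preserve every \(\cD_L\)-submodule of \(\cP_L\).
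\end{lemma}
\begin{proof}
The map \(\ell\) induces a \(\cD_L\)-linear map on the K\"ahler differentials \(L\otimes_\cR\Om_{\cR/\C}\). The elements \(d\vartheta\) generate a free submodule, with quotient \(\cP_L\). This quotient is torsion over \(\cD_L\), because its part of order at most \(j\) has dimension \(O(j^{n-1})\). For \(a\in I\), we can therefore write \(c\,da=b\,d\vartheta\) with \(0\ne c\in\cD_L\) and \(b\in\cD_L^{n^2}\).

In \(\Om_{L/\C}\) we have \(da=0\), while the \(d(\partial^\alpha\vartheta)\) remain independent because \(I\cap A=0\). Hence \(b=0\). Then \(c\circ\ell(a)=0\), so \(\ell(a)=0\) over \(L\). This proves the first assertion. By \eqref{eq:gauge}, both kinds of derivation preserve \(I\).

For a submodule \(N\subset\cP_L\), apply this result to the operator \(P\oplus P\) and the kernel of \(\cR\otimes_A\cR\to\Sym_L(\cP_L/N)\). The part of degree one in the second factor shows that \(N\) is preserved.
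\end{proof}

\subsection{The canonical subspace}\label{sec:basis}

\begin{proof}[Proof of Proposition~\ref{prop:basis}]
Let \(s\) run over a fixed set of homogeneous polynomial generators of \(\cB\). Extend \(\partial_s=\partial/\partial s\) to \(A\) so that it kills \(H\). On \(\cP\) define
\[
 \nabla^s=\pi\circ\widehat{\partial_s},\qquad\Theta=\sum_ss\,\nabla^s .
\]
The operator \(\nabla^s\) satisfies the Leibniz rule over \(\partial_s\), and it lowers the filtration by the weight of \(s\). So the sum is locally finite, and \(\Theta\) preserves each finite-dimensional step of the filtration. It acts as multiplication by \(j\) on \(\cB_+^j\cP/\cB_+^{j+1}\cP\). Since \(\cP\) is filtered free, \(\Theta\) is diagonalizable with nonnegative integer eigenvalues. Moreover \(\cP^\circ=\ker\Theta\) is a filtered complement of \(\cB_+\cP\). Thus \(\cB\otimes\cP^\circ\to\cP\) is a filtered isomorphism.

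Let \(X=\cP/N\) have no \(\cB\)-torsion. Then \(N_A=\cP_A\cap N_\Bbbk\). Lemma~\ref{lem:invariance}, applied to the solution \(u=0\), shows that each \(\nabla^s\) preserves \(N\). An eigenvector \(x\in N\) with eigenvalue \(j>0\) satisfies \(x=j^{-1}\sum s\nabla^sx\), and each \(\nabla^sx\in N\) has lower weight. Induction on weight gives \(N=\cB\otimes(N\cap\cP^\circ)\). So (1) holds with \(X^\circ\) the kernel of \(\Theta\) on \(X\).

The graph of a morphism \(X\to Y\) has torsion-free quotient in \(X\oplus Y\). It is therefore preserved by \(\Theta\oplus\Theta\), and the morphism commutes with \(\Theta\). This proves (2). Applied to the identity, it shows that \(X^\circ\) is independent of the presentation.

If \(X\) is graded, a power of \(q\) maps an invariant space of homogeneous generators into \(\cB_+X\). This gives a presentation by a homogeneous standard operator. For that presentation \(\Theta\) preserves weight, which proves (3).
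\end{proof}

\subsection{Proof of algebraic independence}\label{sec:independence}
Let \(g\) and \(U\) be as in Theorem~\ref{thm:independence}, and choose a presentation \(\cP\to U\). Evaluation along the given coframe maps \(\cR\) to the analytic functions on a ball. Its kernel satisfies the hypotheses of Lemma~\ref{lem:invariance}. Let \(L\) be the resulting field of meromorphic functions. Its field of constants is \(\C\). Reduction of \(\ell\) modulo differential operators gives a \(\Bbbk\)-linear derivation
\[
 \rho:L\longrightarrow\mathcal H=(\cE_L/\cD_L)^{n^2}
\]
that commutes with the \(\partial_i\).

\begin{lemma}\label{lem:product}
With the diagonal action of the \(\partial_i\), the \(\cD_L\)-module \(\mathcal H\otimes_L\mathcal H\) is torsion-free.
\end{lemma}
\begin{proof}
Filter by order. A nonzero element has a nonzero leading symbol in \(\gr\mathcal H\otimes_L\gr\mathcal H\), where \(\gr\mathcal H\) is a sum of copies of \(L[\xi,q^{-1}]/L[\xi]\). An operator with principal symbol \(c\ne0\) acts on leading symbols as \(c(\xi+\eta)\). The orders of the poles give an exhaustive filtration whose quotients are copies of \(L[\xi,\eta]/(q(\xi),q(\eta))\). For \(n\ge3\) this ring is a domain. The element \(c(\xi+\eta)\) is nonzero in it, because a general vector is the sum of two null vectors over an algebraic closure of \(L\).
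\end{proof}

\begin{lemma}\label{lem:descent}
Let \((x_i)\) be a basis of \(U^\circ\), and let \(I\) be a set of indices. Suppose that the vectors
\[
 x_j-\sum_{i\in I}\lambda_{ji}x_i,\qquad j\notin I,
\]
span a \(\cD_L\)-submodule \(N\subset U_L\) over \(L\). If \(\rho(\lambda_{ji})=0\) for all \(j,i\), then all \(\lambda_{ji}\) are constants.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:invariance}, each lift or gauge derivation \(\mathsf w\) satisfies
\begin{equation}\label{eq:riccati}
 \sum_{i\in I}\mathsf w(\lambda_{ji})\,x_i\equiv
 \mathsf wx_j-\sum_{i\in I}\lambda_{ji}\,\mathsf wx_i\pmod N .
\end{equation}
Hence \(\mathsf w\) preserves the algebra \(A[\lambda]\) generated by the coefficients, and also its fraction field \(K\). By hypothesis \(\ell(a)\) is a differential operator for every \(a\in K\). So \eqref{eq:gauge} shows that, on \(K\), each gauge derivation is the lift of its restriction to \(A\).

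We next show that lifting preserves brackets on \(K\). Adjoin free differential variables \(h,h'\). The formulas \(a\mapsto\ell(a)h\) and \(a\mapsto\ell(a)h'\) define derivations that kill \(h,h'\) and commute with the \(\partial_i\). Their commutator vanishes on \(\Bbbk\). It therefore induces a \(\cD_K\)-linear map from \(\Om_{K/\Bbbk}\) to the bilinear differential expressions in \(h,h'\). The source is torsion, since it embeds in \(\Om_{L/\Bbbk}\), which is a quotient of \(\cP_L\). The target is torsion-free, so the commutator is zero. Thus the components of the \(\ell_\alpha\) commute on \(K\), as required.

The derivations from \(\mathcal G\) kill \(U\). By \eqref{eq:riccati} they kill \(\cB[\lambda]\). On the fraction field of \(H\) their only invariants are constants. Differentiating a shortest linear relation shows that \(A[\lambda]=H\otimes_\C\cB[\lambda]\), and that the invariants in this algebra are exactly \(\cB[\lambda]\). On \(A\), the derivation \(\partial_s\) commutes with those from \(\mathcal G\). By the preceding two paragraphs, its lift commutes with them on \(K\). Consequently
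\[
 \widehat{\partial_s}\lambda_{ji}\in\cB[\lambda].
\]
We may therefore compute this element by applying \(\pi\) to the coefficients in \eqref{eq:riccati}, which replaces \(\widehat{\partial_s}x_i\) with \(\nabla^sx_i\). Since \(\Theta x_i=0\), the derivation \(\mathsf e=\sum s\,\widehat{\partial_s}\) kills every \(\lambda_{ji}\). It follows that \(\mathsf e\) is diagonalizable on \(\cB[\lambda]\) with nonnegative eigenvalues.

On the other hand, \([\mathsf e,\widehat{\partial_s}]=-\widehat{\partial_s}\) gives \(\mathsf e(\widehat{\partial_s}\lambda_{ji})=-\widehat{\partial_s}\lambda_{ji}\). Hence \(\widehat{\partial_s}\lambda_{ji}=0\). The one-form \(\sum_\alpha\ell_\alpha(\lambda_{ji})\,d(\partial^\alpha\vartheta)\) now vanishes along both factors of \(A=H\otimes\cB\), so \(\ell(\lambda_{ji})=0\). By \eqref{eq:gauge}, all total derivatives of \(\lambda_{ji}\) vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:independence}]
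Put \(x_0=1\), and write \(x\mapsto\bar x\) for the evaluation map \(U_L\to L\). The map
\[
 U_L\longrightarrow\mathcal H,\qquad\sum c_ix_i\longmapsto\sum c_i\,\rho(\bar x_i)
\]
is \(\cD_L\)-linear. Let \(N\) be its kernel. Choose \(I\) so that the \(\rho(\bar x_i)\), \(i\in I\), form an \(L\)-basis of its image. Then \(0\notin I\), and \(N\) has a basis
\[
 y_j=x_j-\sum_{i\in I}\lambda_{ji}x_i\quad(j\notin I),\qquad y_0=x_0 .
\]

Consider the map
\[
 N\longrightarrow\mathcal H\otimes_L\mathcal H,\qquad
 \sum c_ix_i\longmapsto\sum\rho(c_i)\otimes\rho(\bar x_i).
\]
It commutes with the total derivatives, because \(\rho\) does and is \(\Bbbk\)-linear. It is also \(L\)-linear. Indeed, multiplication by \(b\in L\) produces the extra term \(\rho(b)\otimes\sum c_i\rho(\bar x_i)\), which vanishes on \(N\). The module \(N\) is torsion over \(\cD_L\), so the map is zero by Lemma~\ref{lem:product}. Evaluating it on \(y_j\) gives \(\rho(\lambda_{ji})=0\). The Leibniz rule then gives \(\rho(\bar y_j)=0\).

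Let \(N'\) be the kernel of evaluation on \(N\). It is a \(\cD_L\)-submodule, with basis \(y_j-\bar y_jx_0\) for \(j\notin I\cup\{0\}\). By Lemma~\ref{lem:descent}, these vectors have constant coefficients, so they lie in \(U\). The space \(N'\cap U\) is preserved by the Lie algebra of \(G\), by Lemma~\ref{lem:invariance}, and its elements vanish along a local section of the frame bundle. They therefore vanish on an open set. By analyticity they are zero in \(\Gamma_g\).

Thus \(N'=0\), and \(I\) contains every nonzero index. The elements \(\rho(\bar x_1),\rho(\bar x_2),\ldots\) are linearly independent over \(L\). Since \(\rho\) is a \(\Bbbk\)-linear derivation in characteristic zero, the \(\bar x_i\) are algebraically independent over \(\Bbbk\), and hence over \(\cB\).
\end{proof}

\end{document}
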